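# Backreacting Charged Fermions and the Failure of Strong Cosmic Censorship

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear computations suggest that a massless Dirac field of large charge restores Strong Cosmic Censorship in Reissner–Nordström–de Sitter black holes. It does so by lowering β, the exterior decay rate in units of the surface gravity of the Cauchy horizon, below 1/2. We study the full spherically symmetric Einstein–Maxwell–Dirac system and prove that β > 1/4 already allows the metric to be extended with square-integrable Christoffel symbols. We also prove that β > 1/3 near extremality, for all fermion charges at once. Christodoulou's formulation of the conjecture therefore fails nonlinearly in this model, and no charge restores it. Below an explicit charge, the extensions are $C^1$ and solve all the field equations weakly.

## I. Introduction

In Christodoulou's formulation [1], Strong Cosmic Censorship (SCC) asserts that the development of generic initial data has no extension with a continuous metric and locally square-integrable Christoffel symbols. For Reissner–Nordström–de Sitter (RNdS) black holes it is usually tested through

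$$\beta=\inf_\omega\,(-\operatorname{Im}\omega)/\kappa_-, \tag{1}$$

where ω runs over the nonzero quasinormal modes (QNMs) and $\kappa_-$ is the surface gravity of the Cauchy horizon. For scalar fields the threshold is β = 1/2, and numerical work shows that it is exceeded near extremality [2]. Charging the scalar lowers β [3], although small oscillations ("wiggles") can lift it above 1/2 again [4].

Ge et al. [5] and Destounis [6] treated massless charged fermions. They obtained the same threshold from the stress tensor of a linear mode, and found numerically a critical charge above which β < 1/2. Destounis also found wiggles, which produce narrow windows of violation beyond that charge. Later studies of fermions are likewise linear and use the threshold 1/2 [7].

The rigorous work closest to ours is the following. Hintz [8] located the neutral scalar QNMs of size $O(\kappa_-)$ near extremality. Costa, Girão, Natário and Silva [9] and Rossetti [10] constructed nonlinear extensions for scalar fields, assuming a decay rate on the event horizon. Tresoldi [11] proved the stability of Schwarzschild for the spherically symmetric Einstein–massless Dirac system.

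In this paper we include the backreaction of the fermions and assume nothing about their decay. We show that β > 1/4 suffices for the extensions that SCC forbids, and that near extremality no charge brings β down to that value. The critical charge of [5, 6] thus concerns the integrability of one component of the stress tensor. It does not mark the return of inextendibility.

## II. Charged fermions coupled to Reissner–Nordström–de Sitter spacetime

The background has $f=1-2M/r+Q^2/r^2-\Lambda r^2/3$, with $Q\neq0$ and roots $r_n<0<r_-<r_+<r_c$. The surface gravities are $\kappa_h=|f'(r_h)|/2$. By *extremal* we mean $r_-=r_+<r_c$.

Two massless spinors of charge $q$ that fill the $j=1/2$ shell, with a common radial part, have a spherically symmetric current and stress tensor [11, 12]. This is the multipole ξ = 1 of [6]. We write

$$ds^2=-\Omega^2du\,dv+r^2dS^2,\qquad L=\log\Omega^2,\qquad H=\Omega/2r,\qquad D=\partial-iqA .$$

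The radial part consists of an ingoing amplitude $a$ and an outgoing amplitude $b$, with $a\sqrt{dv}$ and $b\sqrt{du}$ invariant under reparametrization. We normalize them so that the Dirac stress tensor is

$$4\pi r^2T_{vv}=-\operatorname{Im}(\bar aD_va),\quad 4\pi r^2T_{uu}=-\operatorname{Im}(\bar bD_ub),\quad 4\pi r^2T_{uv}=H\operatorname{Im}(\bar ab).$$

Its angular part is fixed by tracelessness. With $\mathcal Q(u,v)$ the enclosed charge, the field equations are

$$D_ua=-Hb,\qquad D_vb=Ha, \tag{2}$$

$$\mathcal Q_v=q|a|^2,\qquad \mathcal Q_u=-q|b|^2,\qquad \partial_uA_v-\partial_vA_u=-\frac{\Omega^2\mathcal Q}{2r^2}, \tag{3}$$

$$(rr_v)_u=-\frac{\Omega^2}4\Big(1-\frac{\mathcal Q^2}{r^2}-\Lambda r^2\Big)+H\operatorname{Im}(\bar ab), \tag{4}$$

$$L_{uv}=\frac{\Omega^2}{2r^2}+\frac{2r_ur_v}{r^2}-\frac{\Omega^2\mathcal Q^2}{r^4}-\frac{4H}{r^2}\operatorname{Im}(\bar ab), \tag{5}$$

$$\partial_v\frac{r_v}{\Omega^2}=\frac{\operatorname{Im}(\bar aD_va)}{r\Omega^2},\qquad \partial_u\frac{r_u}{\Omega^2}=\frac{\operatorname{Im}(\bar bD_ub)}{r\Omega^2}. \tag{6}$$

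The constraints (6) propagate, because (2)–(5) imply $\partial_u[rr_{vv}-rr_vL_v-\operatorname{Im}(\bar aD_va)]=0$ and its counterpart with $u$ and $v$ exchanged. The mass function ϖ is defined by $-4r_ur_v/\Omega^2=1-2\varpi/r+\mathcal Q^2/r^2-\Lambda r^2/3$. It obeys

$$\varpi_v=\frac{\mathcal Q\mathcal Q_v}{r}+\frac{2}{\Omega^2}\big[r_vH\operatorname{Im}(\bar ab)+r_u\operatorname{Im}(\bar aD_va)\big], \tag{7}$$

and a similar equation in $u$.

To pose data, fix $r_-<r_1<r_+<r_0<r_c<r_2$. Let $\mathcal C_0$ consist of two future-directed null segments leaving a sphere of radius $r_0$. The ingoing one ends at $r_1$ and the outgoing one at $r_2$. We parametrize both by $r$ and gauge $A$ to zero along them.

The free data are $b$ on the first segment, $a$ on the second, and $(\varpi,\mathcal Q)$ at the vertex. We set

$$\varepsilon=\|(a,b)\|_{C^1},\qquad d=|\varpi-M|+|\mathcal Q-Q|.$$

Small data on a spacelike slice crossing both horizons induce small data of this kind.

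## III. QNMs of charged fermions: a bound for all charges

On the background take $dx=dr/f$, $u=t-x$, $v=t+x$ and $A=-Q\,dt/r$. For $(a,b)=e^{-i\omega t}(\psi_1,\psi_2)$, Eq. (2) becomes

$$\frac{d\psi}{dx}=\begin{pmatrix}-i(\omega-qQ/r)&W\\ W&i(\omega-qQ/r)\end{pmatrix}\psi,\qquad W=\frac{\sqrt f}{r}. \tag{8}$$

This is the radial system of [6], with $\psi_{1,2}=F\mp iG$. A QNM is a solution that is smooth across both future horizons. From now on β refers to the QNMs of (8).

**Theorem 1.**

(a) *As the horizon radii tend to those of any extremal black hole,*

$$\liminf\ \inf_{q\in\mathbb R}\beta\ \ge\ \frac12-\frac1{2\pi}\ >\ \frac13 .$$

(b) *If $q$ is fixed and the limiting black hole has $q^2Q^2<1-2\Lambda r_+^2$, then $\liminf\beta\ge\min\{\tfrac12+\nu,\tfrac32\}$. Here $\nu=\mu\sqrt{1-\mu^2q^2Q^2}$ and $\mu=(1-2\Lambda r_+^2)^{-1/2}$.*

(c) *For any fixed subextremal black hole, $\liminf_{|q|\to\infty}\beta\ge\min(\kappa_+,\kappa_c)/2\kappa_-$.*

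The proof is in Appendix A. Near extremality the radial equation splits into two hypergeometric problems. Above the charge in (b), joining them involves a rapidly varying phase, which is the source of the wiggles. We discard the phase and match only two conserved quantities, and this bounds the depth of every wiggle. The bound in (c) coincides with the WKB limit found in [5].

## IV. Backreaction and Strong Cosmic Censorship

Let $\beta_*=\min\{\beta,\ 3\kappa_+/2\kappa_-,\ 3\kappa_c/2\kappa_-\}$. The last two entries appear because we use only one derivative of the data.

**Theorem 2.** *Fix a subextremal black hole, a charge $q$, and $0<\gamma<\min(\beta_*,\tfrac12)$. If ε and $d$ are small enough, the solution of (2)–(6) has a Cauchy horizon $\{V=0\}$, in suitable null coordinates $(u,V)$, with the following properties.*

(i) *The metric extends continuously and nondegenerately to $V=0$, and its Christoffel symbols are $O(|V|^{2\gamma-1})$. There are infinitely many local extensions to $V>0$ with a continuous metric and Christoffel symbols in $L^p_{\rm loc}$ whenever $p(1-2\gamma)<1$. They solve the field equations on both sides of the horizon. Across it they solve them in the sense of distributions, except possibly for the $VV$ constraint.*

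(ii) *If $\beta_*>1/2$, infinitely many of these extensions have a $C^1$ metric, a continuous spinor and a locally integrable stress tensor. They solve all the field equations in the sense of distributions.*

The proof is in Appendices B and C, and the reason for the new threshold is simple. Decay like $e^{-\beta\kappa_-v}$, with $V=-e^{-\kappa_-v}$, makes the ingoing amplitude of size $|V|^{\beta-1/2}$ in a regular frame. Then $T_{VV}\sim|V|^{2\beta-2}$, and (6) gives $r_V\sim|V|^{2\beta-1}$, as in null-dust models [13]. This is square integrable for β > 1/4.

For a scalar field, the analogue of (5) contains $\partial_u\phi\,\partial_V\phi\sim|V|^{\beta-1}$, and it is this term that requires β > 1/2. The corresponding fermionic term, $H\operatorname{Im}(\bar ab)\sim|V|^{\beta-1/2}$, contains no derivative and is square integrable for every β > 0.

Since $\kappa_+/\kappa_-\to1$ and $\kappa_c/\kappa_-\to\infty$ at extremality, Theorems 1 and 2 combine to give our main result.

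**Corollary.** *Every extremal RNdS black hole has a neighborhood in parameter space with the following property. For each subextremal black hole in it and **every** $q\in\mathbb R$, all sufficiently small spherically symmetric perturbations can be extended across the Cauchy horizon with a continuous metric and Christoffel symbols in $L^3_{\rm loc}$.*

*If $q^2Q^2<1-2\Lambda r_+^2$ at the extremal point and the black hole is close enough to it, the extensions can be taken to be $C^1$ weak solutions.*

*Extensions with Christoffel symbols in $L^2_{\rm loc}$ also exist, for small data and all large $|q|$, on every black hole with $\kappa_-<2\min(\kappa_+,\kappa_c)$.*

These perturbations form an open set, so Christodoulou's formulation of SCC is false for the system (2)–(6). The last statement reaches well away from extremality. For example, $r_-:r_+:r_c=4:5:15$ gives $\kappa_-\approx1.66\,\kappa_+$ and $\kappa_c>\kappa_+$. At large charge, the criterion of [5, 6] counts this black hole as respecting SCC.

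## V. Conclusions

We have proved that charged massless fermions do not restore Christodoulou's formulation of SCC near extremality in spherical symmetry. The result is nonlinear, starts from data that cover the exterior, and holds for every charge. Below the charge in Theorem 1(b), it also establishes the non-uniqueness of weak solutions suggested by the numerics of [5, 6].

For β ≤ 1/2 we do not claim that $T_{VV}$ is integrable. A weaker conjecture that forbids only extensions with an integrable stress tensor may therefore still hold there. Our estimates are upper bounds, so we have not shown that the threshold 1/4 is sharp. The spinors are classical, and the required smallness of the data depends on the black hole and on $q$. We do not treat non-spherical perturbations, or rough data of the kind used in [14].

## Appendix A: The spectral gap

The Heun form of the radial equation [15], the near-horizon spinor solution [16], near–far matching [17] and the inversion that exchanges horizons [18] are known devices. We use them here with error bounds that cover all frequencies and charges.

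### 1. Normal form

The variable $s=\frac{(r-r_+)(r_c-r_n)}{(r-r_n)(r_c-r_+)}$ sends $r_-,r_+,r_c,r_n$ to $-k,0,1,\infty$. Equation (8) becomes

$$\psi'=\begin{pmatrix}-i\Theta&U\\U&i\Theta\end{pmatrix}\psi,\quad \Theta=\frac{\theta_+}s+\frac{\theta_-}{s+k}+\frac{\theta_c}{s-1},\quad U=\frac{\mu}{\sqrt{s(s+k)(1-s)}}, \tag{A1}$$

where $\theta_h=(\omega-qQ/r_h)/f'(r_h)$ and $\mu^2=3/[\Lambda(r_--r_n)(r_c-r_+)]$. The four $\theta_h$ sum to zero. At extremality $k\to0$, with $k\asymp\kappa_+$ and $\kappa_-/\kappa_+=1+O(k)$, and μ tends to its value in Theorem 1.

For a QNM, $s^{i\theta_+}(\psi_1,s^{-1/2}\psi_2)$ is analytic at $s=0$, and $(1-s)^{-i\theta_c}((1-s)^{-1/2}\psi_1,\psi_2)$ is analytic at $s=1$.

Put $\alpha=-\operatorname{Im}\omega$. In these variables the exponents at $s=0$ are $0$ and $2i\theta_+-\frac12$, and the latter has real part $\alpha/\kappa_+-\frac12$. For $\alpha<3\kappa_+/2$, the analytic solution is therefore the only $C^1$ solution up to a factor. It can be normalized to depend continuously on the parameters. Its first component is nonzero at $s=0$ if $\alpha<\kappa_+/2$. The same statements hold at $s=1$, with $\kappa_c$ and the second component.

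The quantities $J=|\psi_2|^2-|\psi_1|^2$ and $N=|\psi_1|^2+|\psi_2|^2$ satisfy

$$dJ/dx=2\alpha N. \tag{A2}$$

If α ≤ 0, a QNM has $J<0$ near $s=0$ and $J>0$ near $s=1$, which contradicts (A2). Hence α > 0.

Suppose that Theorem 1 fails. Then there is a sequence of QNMs with $\alpha\le\sigma\min(\kappa_+,\kappa_c)$, where

- $\sigma<\frac12-\frac1{2\pi}$ in case (a),
- $\sigma<\min\{\frac12+\nu,\frac32\}$ in case (b),
- $\sigma<\frac12$ in case (c).

We pass to subsequences freely, and implied constants are uniform along the sequence. By complex conjugation we may assume $qQ\ge0$. We will use

$$W^2\asymp s(s+k)(1-s),\qquad \frac{dx}{ds}\asymp W^{-2},\qquad e^{2\alpha x}\asymp\Big(\frac s{s+k}\Big)^{\alpha/\kappa_+}(1-s)^{-\alpha/\kappa_c}. \tag{A3}$$

### 2. Two estimates

*Near the horizons.* The ratio $Z=\psi_2/\psi_1$ obeys $Z'=2i\Theta Z+U(1-Z^2)$. For σ < 1/2 this gives

$$Z(s)=\int_0^se^{2i\int_{s'}^s\Theta}\,U(1-Z^2)\,ds'.$$

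For small $s/k$ the kernel is $O((s/s')^\sigma(ks')^{-1/2})$. A continuity argument, and the same argument at $s=1$, yield

$$|Z|\lesssim(s/k)^{1/2}\ \text{ for small } s/k,\qquad |1/Z|\lesssim(1-s)^{1/2}\ \text{ for small } 1-s, \tag{A4}$$

uniformly in $q$ and Re ω. The second bound also holds in case (b), since $\alpha/\kappa_c\to0$.

*Adiabatic intervals.* Let $P=\operatorname{Re}\omega-qQ/r$. Consider an interval on which $\alpha\Delta x$ is bounded and either $\int U\,ds\le h$ or $|W/P|\le h$, with $h$ small. Up to $O(h)$, its transfer matrix is diagonal, with entries of modulus $e^{\mp\alpha\Delta x}$.

In the first case this is Gronwall's inequality. In the second, diagonalize the α-independent part of (8) by a matrix $1+O(W/P)$. The remaining terms have integral $O(h\alpha\Delta x+\operatorname{Var}(W/P))$. The variation is $O(h)$, because $(W/P)^2$ is a rational function of $r$ of bounded degree.

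### 3. Large charge

Suppose $|q|\to\infty$, so that σ < 1/2. Fix a small η and work on $[\eta k,1-\eta]$. The function $y=P/W$ satisfies

$$y'=U\big(qQ-y\,r^2\,dW/dr\big),\qquad |dW/dr|\lesssim\eta^{-1/2}.$$

Thus $y'\ge\frac12qQ\,U$ wherever $|y|\le|q|^{1/2}$. That set is therefore an interval, on which $\int U\,ds\lesssim|q|^{-1/2}$. Outside it, $|W/P|\le|q|^{-1/2}$.

The whole transfer matrix is then diagonal up to $o(1)$, and (A3) gives $e^{2\alpha\Delta x}\lesssim\eta^{-2\sigma}$. By (A4), at $s=1-\eta$ we have both

$$|Z|\le C\eta^{1/2-2\sigma}+o(1)\qquad\text{and}\qquad|1/Z|\le C\eta^{1/2},$$

with $C$ independent of η. These are incompatible for small η. This proves (c), and it reduces (a) and (b) to the case where $q$ converges and $k\to0$.

### 4. The throat

Set $\ell=k+|\operatorname{Re}\omega-qQ/r_+|$, in units where $r_+=1$. In this subsection suppose $\ell\to0$.

Put $\hat q=\operatorname{Re}(\theta_++\theta_-)$, which tends to $qQ\mu^2$. The imaginary part of $\theta_++\theta_-$ is $O(k)$. For fixed $c>0$ and $c\ell\le s\le\frac12$,

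$$s\psi'=\big[B+O(s+\ell/s)\big]\psi,\qquad B=\begin{pmatrix}-i\hat q&\mu\\\mu&i\hat q\end{pmatrix}. \tag{A5}$$

The limit of $B$ has eigenvalues $\pm\nu$, with $\nu^2=\mu^2-\hat q^2$, and eigenvectors $e_\pm=(1,(i\hat q\pm\nu)/\mu)$.

Normalized at $s=\frac12$, the QNMs converge to a solution $\psi^{\rm far}$ of the extremal equation that is regular at $s=1$. Its frequency is real, so its flux $J$ is a positive constant. We claim that

$$N(s)\lesssim(s/\ell)^{1/4}N(c\ell)\qquad\text{for } c\ell\le s\le1-\eta. \tag{A6}$$

Suppose first that $\nu=i\delta$ with δ ≥ 0. Then $\|e^{tB}\|\lesssim e^{|t|/8}$, and the error in (A5) has bounded integral against $ds/s$. The propagator between $s$ and $s'$ is therefore $O(\max(s/s',s'/s)^{1/8})$, which gives (A6).

Suppose next that ν > 0. Write $\psi=c_+e_++c_-e_-$ and $\varrho=c_+/c_-$, so that

$$s\varrho'=2\nu\varrho+O(s+\ell/s+o(1))(1+|\varrho|^2).$$

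The recessive solution at $s=0$ has zero flux, so it is not $\psi^{\rm far}$. Hence $\varrho\to0$ for $\psi^{\rm far}$ as $s\to0$. A small disc about $\varrho=0$ is invariant under decreasing $s$ as long as the error term is small. So for each small $h>0$ there is a $K$ such that eventually

$$|\varrho|\le h\quad\text{on }[K\ell,1/K]. \tag{A7}$$

On this interval $|c_-|$ decreases with $s$, and (A6) follows.

### 5. Frequencies with $\ell/k\to\infty$

Here $|\operatorname{Re}\theta_+|\to\infty$ and $|\theta_-|+k|\theta_c|\lesssim|\theta_+|$. Put $\tau=s/k$ and $Z=\sqrt\tau\,\zeta$. Then

$$\big(\tau\partial_\tau+\tfrac12-2i\theta_+\big)\zeta=2i(s\Theta-\theta_+)\zeta+\frac{\mu(1-\tau\zeta^2)}{\sqrt{(1+\tau)(1-k\tau)}} .$$

Work with power series in τ, with norm $\sum|\zeta_n|\rho^n$. The operator on the left has an inverse of norm at most $1/(2|\operatorname{Re}\theta_+|)$, while $s\Theta-\theta_+$ has norm $O(\rho|\theta_+|)$. For a small fixed ρ, a contraction argument gives $\zeta=O(1/|\theta_+|)$. Hence $Z(\rho k)\to0$.

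Let $s_0=c\min(\ell,1)$ with $c$ small. On $[\rho k,s_0]$ we have $|W/P|\lesssim c$, so the adiabatic estimate gives $|Z(s_0)|\le\frac12$. This means $J(s_0)\le-\frac35N(s_0)$. On the other hand, $J(1-\eta)>0$ by (A4).

Now use (A6) if $\ell\to0$, and Gronwall's inequality otherwise. With (A2) and (A3) this gives

$$J(1-\eta)-J(s_0)\lesssim kN(s_0)\int_{s_0}^1\Big(\frac s{s_0}\Big)^{1/4}\frac{ds}{s^2}\lesssim\frac k{s_0}N(s_0)=o(N(s_0)),$$

a contradiction.

### 6. Frequencies with $\ell/k$ bounded

Now $(\theta_+,\theta_-)\to(\theta,\theta')$, with $\theta+\theta'=\hat q$. Put $w=\theta-\theta'$ and $z=\frac12-iw$, so that $\operatorname{Re}z=\frac12-\lim\alpha/\kappa_+\ge\frac12-\sigma$. In the variable τ, Eq. (A1) tends to the model with

$$\Theta=\frac\theta\tau+\frac{\theta'}{1+\tau},\qquad U=\frac\mu{\sqrt{\tau(1+\tau)}} . \tag{A8}$$

The regular solution $\psi^{\rm near}$ of the model has

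$$\psi_1=\tau^{-i\theta}(1+\tau)^{-i\theta'}\,\frac{{}_2F_1(-i\hat q+\nu,\,-i\hat q-\nu;\,\frac12-2i\theta;\,-\tau)}{\Gamma(\frac12-2i\theta)} .$$

By Gauss's connection formula, as $\tau\to\infty$,

$$\psi^{\rm near}\sim\sum_\pm C(\pm\nu)\,\tau^{\pm\nu}e_\pm,\qquad C(\nu)=\frac{\Gamma(2\nu)}{\Gamma(\nu-i\hat q)\,\Gamma(z+\nu)} . \tag{A9}$$

For ν > 0 we use only the leading term, which is valid also when 2ν is an integer. In that case (A7) forces $C(\nu)=0$, so $\operatorname{Re}z\le-\nu$ and $\sigma\ge\frac12+\nu$. This is a contradiction, and (b) is proved.

It remains to treat $\nu=i\delta$ with $0\le\delta<\hat q$. This occurs only in case (a), where $\operatorname{Re}z>0$. The flow of $B$ conserves both $J$ and

$$E=\hat qN-2\mu\operatorname{Im}(\bar\psi_1\psi_2).$$

By (A5), $s\,\partial_s(J,E)=O(s+k/s)N$. Normalize the QNM by $N(k)+N(\frac12)=1$. The propagator bound gives $N\lesssim\min\{(s/k)^{1/4},s^{-1/4}\}$, so $J$ and $E$ change by $O(K^{-3/4})$ across $[Kk,1/K]$.

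Pass to the limit along the sequence and then let $K\to\infty$. The value of $(J,E)$ for a multiple of $\psi^{\rm near}$ at $\tau=\infty$ then equals its value for a multiple of $\psi^{\rm far}$ at $s=0$. The two multiples are not both zero.

We now compute these values. For δ > 0,

$$J(e_\pm)=\pm\frac{2\delta(\hat q\pm\delta)}{\mu^2},\qquad E(e_\pm)=\frac{2\delta^2(\hat q\pm\delta)}{\mu^2},$$

and the cross terms vanish. Put $G_\pm=\sinh\pi(\hat q\mp\delta)/|\Gamma(z\pm i\delta)|^2$. Using $|\Gamma(iy)|^2=\pi/(y\sinh\pi y)$ in (A9), we find for $\psi^{\rm near}$

$$E=\frac{|\Gamma(1+2i\delta)|^2}{2\pi}(G_++G_-)>0,\qquad \frac JE=\frac{G_+-G_-}{\delta(G_++G_-)}=\frac{\tanh(\delta\,m(w))}{\delta},$$

where

$$m(w)=\frac1{2\delta}\int_{-\delta}^{\delta}\Big[2\operatorname{Im}\frac{\Gamma'}{\Gamma}\big(\tfrac12-iw+it\big)-\pi\coth\pi(\hat q+t)\Big]dt .$$

The limits at $\tau=\infty$ are approached uniformly in the parameters. These formulas therefore extend by continuity to δ = 0, where $J/E=m(w)$.

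The far problem is the same model. The substitution $\tau=(1-s)/s$, $\psi\mapsto(\psi_2,-\psi_1)$ turns the extremal equation into (A8) with $(\theta,\theta')=(-\theta_c,-\theta_n)$. It preserves $E$ and reverses $J$. The parameter $w$ is replaced by the real number $\tilde w=\hat q+2\theta_n$. We have $\tilde w>\hat q$, because $\omega-qQ/r_n>0$ and $f'(r_n)>0$.

Since $E>0$ on both sides, both multiples are nonzero and the ratios $J/E$ agree. Hence

$$m(w)+m(\tilde w)=0. \tag{A10}$$

For real $y$, $\operatorname{Im}(\Gamma'/\Gamma)(\frac12+iy)=\frac\pi2\tanh\pi y$. So $m(\tilde w)$ is the average over $|t|\le\delta$ of

$$-\pi\big[\tanh\pi(\tilde w+t)+\coth\pi(\hat q+t)\big].$$

As $\tilde w>\hat q>\delta$, and $\tanh+\coth\ge2$ on the positive axis, we get $m(\tilde w)\le-2\pi$.

For $X=\operatorname{Re}z>0$ and real $y$,

$$\operatorname{Im}\frac{\Gamma'}\Gamma(X+iy)=\sum_{n\ge0}\frac y{(n+X)^2+y^2}\le\frac1{2X}+\frac\pi2,$$

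so $m(w)\le1/X$. Equation (A10) now gives $X\le1/2\pi$, that is, $\sigma\ge\frac12-\frac1{2\pi}$. This contradiction proves (a). ∎

## Appendix B: Nonlinear decay in the exterior

### 1. Linear decay

Let $\mathcal C_t$ be the translate of $\mathcal C_0$ by Killing time $t$. In a stationary gauge, the map $S(t)$ from linear data on $\mathcal C_0$ to data on $\mathcal C_t$ is a strongly continuous semigroup on $C^1\times C^1$.

First drop the coupling $H$ in (2). Then $a$ is transported along ingoing rays, and $S(t)a=e^{i\chi}(\varphi_t')^{1/2}\,a\circ\varphi_t$. Here χ is a smooth phase and $\varphi_t$ is the flow of $\dot r=f/2$ on $[r_0,r_2]$. This flow contracts to $r_c$, with $\varphi_t'\asymp e^{-\kappa_ct}$.

Terms in which $a$ is not differentiated are compact. The essential norm is therefore $O(\sup(\varphi_t')^{3/2})=O(e^{-3\kappa_ct/2})$. The same holds for $b$, with $\kappa_+$ in place of $\kappa_c$.

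The coupling adds $-\int Hb\,du$ to $a$, in the gauge $A_u=0$. Since $D_vb=Ha$, two $v$-derivatives of this term are bounded by the $C^1$ norm of the data. It is therefore compact, and so is the corresponding term for $b$. The essential growth bound of $S$ is thus at most $-\frac32\min(\kappa_+,\kappa_c)$.

The growth bound of a strongly continuous semigroup is the larger of its essential growth bound and the spectral bound of its generator. The spectrum to the right of the essential bound consists of eigenvalues [19]. An eigenvector here is a mode that is $C^1$ across both horizons, hence a QNM by Appendix A.1. We conclude that

$$\|S(t)\|\le Ce^{-\alpha t}\qquad\text{for every }\alpha<\beta_*\kappa_-. \tag{B1}$$

### 2. Iteration

Fix a large $T$. In the background, the region between $\mathcal C_0$ and $\mathcal C_T$ with $r_1\le r\le r_2$ is compact. It contains its own past down to $\mathcal C_0$, because both boundaries $r=r_{1,2}$ are spacelike. The same is true of a slight enlargement.

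In the gauge $A_u=0$, Eqs. (2)–(5) are semilinear and contain no transverse derivative of the spinor. Picard iteration along characteristics therefore solves them on this region for small data, with $r\in C^2$ and $L,a,b,\mathcal Q,A_v\in C^1$.

The spinor enters (3)–(6) quadratically. In these norms, $(r,L,\mathcal Q,A_v)$ thus differs from the background by $O_T(d+\varepsilon^2)$, and $(a,b)$ differs from the linear solution by $O_T(\varepsilon(d+\varepsilon^2))$.

A neighborhood of $\mathcal C_T$ lies in the domain of dependence of $\mathcal C_{T-1}$. By (B1) and stationarity, the linear solution is $O(\varepsilon e^{-\alpha T})$ in $C^1$ there, with a constant independent of $T$.

Take the new vertex at $r=r_0$, on the same ingoing ray as the vertex of $\mathcal C_T$. Putting the new data in the form of Sec. II requires a change of parameters and of phase. Both are $O_T(d+\varepsilon^2)$-close in $C^2$ to the background ones. Using also (3) and (7), the new data satisfy

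$$\varepsilon'\le\big[Ce^{-\alpha T}+C_T(d+\varepsilon^2)\big]\varepsilon,\qquad d'\le d+C_T\varepsilon^2 .$$

Given $\alpha'<\alpha$, choose $T$ so that $Ce^{-\alpha T}\le\frac12e^{-\alpha'T}$, and then take ε and $d$ small. Induction gives $\varepsilon_n\le e^{-\alpha'nT}\varepsilon$ and $d_n\le d+O(\varepsilon^2)$. The solution therefore exists for all time in $r_1\le r\le r_2$.

We may take $r_1$ as close to $r_-$ as we like. Indeed, in the background a late ingoing ray reaches any given radius above $r_-$ inside the domain of dependence of $\mathcal C_0$. One preliminary step thus supplies small data on the longer segment.

### 3. Data for the interior

On the spacelike curve $\Sigma=\{r=r_1\}$, choose new null coordinates with $u+v=0$, $v\ge0$ and $r_u=r_v=-\Omega^2/2$. In each step this is a $C^2$ change of coordinates, close to the background one. The coordinate $v$ advances by $T[1+O(d+\varepsilon^2)]$ per step. Hence, for any $\alpha<\beta_*\kappa_-$ and small enough data,

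$$|a|+|D_va|+|b|+|D_ub|\le\varepsilon_1e^{-\alpha v}\quad\text{on }\Sigma, \tag{B2}$$

with $\varepsilon_1=O(\varepsilon)$. Moreover, on Σ the quantities $\Omega^2$, $\mathcal Q$, $L_u$ and $L_v$ lie within $O(d+\varepsilon^2)$ of $\Omega_1^2:=|f(r_1)|$, $Q$, $f'(r_1)/2$ and $f'(r_1)/2$, respectively.

## Appendix C: Regularity at the Cauchy horizon

We use a blueshift bootstrap of the kind developed for scalar fields in [9, 10, 20]. Choose $\alpha<\beta_*\kappa_-$ and η > 0 with

$$\gamma(\kappa_-+\eta)<\alpha<\tfrac12(\kappa_--\eta).$$

### 1. Bootstrap

On compact past subsets of $\{u\le0,\ u+v\ge0\}$, assume

$$|L_u+\kappa_-|,\ |L_v+\kappa_-|\le\eta,\qquad |r_u|,|r_v|\le1,\qquad \tfrac12r_-\le r\le2r_-,\qquad|\mathcal Q|\le2|Q|. \tag{C1}$$

Constants in this subsection do not depend on $r_1$. By (C1), $\Omega^2\lesssim\Omega_1^2e^{-(\kappa_--\eta)(u+v)}$. So for $0\le c<j(\kappa_--\eta)/2$,

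$$\int_{-v}^u\Omega^je^{cu'}du'\lesssim\Omega_1^je^{-cv},\qquad\int_{-u}^v\Omega^je^{-cv'}dv'\lesssim\Omega_1^je^{cu}. \tag{C2}$$

Let $M_a=\sup e^{\alpha v}|a|$ and $M_b=\sup e^{-\alpha u}|b|$. Equations (2), (B2) and (C2) give $M_a\lesssim\varepsilon_1+\Omega_1M_b$ and $M_b\lesssim\varepsilon_1+\Omega_1M_a$. Both are therefore $O(\varepsilon_1)$ when $\Omega_1$ is small.

Commuting (2) gives

$$D_uD_va=-H_vb+\Big(\frac{iq\Omega^2\mathcal Q}{2r^2}-H^2\Big)a, \tag{C3}$$

with $|H_v|\lesssim\Omega$, and a similar equation for $D_vD_ub$. Applying (C2) again,

$$|a|+|D_va|\lesssim\varepsilon_1e^{-\alpha v},\qquad|b|+|D_ub|\lesssim\varepsilon_1e^{\alpha u}.$$

Next integrate (6) from Σ. For $v'\le v$ we have $\Omega^2(u,v)\le e^{-(\kappa_--\eta)(v-v')}\Omega^2(u,v')$, and likewise in $u$. Since $2\alpha<\kappa_--\eta$, we obtain

$$|r_v|\lesssim\Omega^2+\varepsilon_1^2e^{-2\alpha v},\qquad|r_u|\lesssim\Omega^2+\varepsilon_1^2e^{2\alpha u}. \tag{C4}$$

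In (5), use $\Omega|a||b|\le\Omega^2+|a|^2|b|^2$. This gives the key bound

$$|L_{uv}|\lesssim\Omega^2+\varepsilon_1^4e^{2\alpha(u-v)}. \tag{C5}$$

Integrating (3), (C4) and (C5) shows that $\mathcal Q$, $r$, $L_u$ and $L_v$ differ from their values on Σ by $O(\Omega_1^2+\varepsilon_1^2)$. As $r_1\to r_-$, we have $\Omega_1\to0$ and $f'(r_1)/2\to-\kappa_-$. Choosing first $r_1$ and then the size of the data, we improve (C1). The solution therefore exists, and obeys these bounds, in the whole region.

### 2. Proof of Theorem 2(i)

Restrict $u$ to a compact interval $[u_0,0]$ and define

$$V=-\int_v^\infty\Omega^2(0,v')\,dv'.$$

In the coordinates $(u,V)$, the conformal factor is $\hat\Omega=\Omega/\Omega(0,v)$ and the ingoing amplitude is $\hat a=a/\Omega(0,v)$. By (C1), $|V|\asymp\Omega^2(0,v)\gtrsim e^{-(\kappa_-+\eta)v}$, so $e^{-2\alpha v}\lesssim|V|^{2\gamma}$.

Since $\partial_v\log\hat\Omega^2=-\int_u^0L_{uv}\,du'$, the bounds above give

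$$|r_V|+|\partial_V\log\hat\Omega^2|+|\hat a|^2\lesssim|V|^{2\gamma-1},\qquad|r_u|+|\partial_u\log\hat\Omega^2|\lesssim1. \tag{C6}$$

Hence $r$ and $\hat\Omega$ have continuous positive limits at $V=0$. The bound (C6) also controls all the Christoffel symbols. The past of a point of $\{V=0\}$ contains a noncompact part of Σ, so this boundary is a Cauchy horizon.

In the gauge $A_v=0$, the $v$-derivatives of $r_u$, $L_u$, $b$, $D_ub$, $\mathcal Q$, $A_u$ and $\partial_uA_u$ decay exponentially. These quantities converge uniformly at $V=0$. The limits satisfy the constraints in the $u$ direction, so they are characteristic data of the class used in Appendix B.

On the ray $u=u_0$, $V\ge0$, prescribe $\hat a$ freely, continue $\hat\Omega$, and choose the initial value of $r_V$. Solve the resulting characteristic problem locally. The fields $r$, $r_u$, $\hat\Omega$, $L_u$, $b$, $\mathcal Q$ and $A_u$ are continuous across $V=0$, and all source terms in (2)–(5) are locally integrable by (C6). So every equation except the $VV$ constraint holds across the horizon. The free function $\hat a$ gives infinitely many extensions.

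### 3. Proof of Theorem 2(ii)

Let $\beta_*>1/2$. Then (B2) holds with a rate $\alpha_1\in(\frac12\kappa_-,\frac34\kappa_-)$. Run the bootstrap with α and η such that $\alpha_1<2\alpha<\kappa_--\eta$ and $\kappa_-+\eta<2\alpha_1$. The last inequality gives

$$e^{-\alpha_1v}\lesssim e^{\alpha_1u}\,\Omega/\Omega_1,\qquad\int_{-v}^u\Omega e^{\alpha_1u'}du'\lesssim\Omega e^{\alpha_1u}.$$

Repeat the argument for $M_a$ and $M_b$, now with the suprema of $\Omega_1|a|/(\Omega e^{\alpha_1u})$ and $|b|/e^{\alpha_1u}$. With constants now allowed to depend on $r_1$, it yields $|a|\lesssim\Omega e^{\alpha_1u}$ and $|b|\lesssim e^{\alpha_1u}$.

Put $\phi=\Omega D_v(a/\Omega)$. The terms containing $L_v$ cancel between (2) and (C3), leaving

$$D_u\phi=\frac{Hr_v}rb+\Big(\frac{iq\Omega^2\mathcal Q}{2r^2}-H^2-\frac12L_{uv}\Big)a=O\big((\Omega^2+e^{-2\alpha v})\,\Omega e^{\alpha_1u}\big).$$

Integrating from Σ with (C2), and using $\alpha_1<2\alpha$, gives $|\phi|\lesssim e^{-\alpha_1v}$. Thus $D_v(a/\Omega)$ decays exponentially for $u\in[u_0,0]$.

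It follows that $\hat a$ is continuous up to $V=0$ and that $T_{VV}$ is integrable. Equation (6) reads

$$\partial_v\frac{r_v}{\Omega^2}=\frac1r\operatorname{Im}\Big[\overline{(a/\Omega)}\,D_v(a/\Omega)\Big],$$

so $r_V$ is continuous up to $V=0$. By (5), so is $\partial_V\hat\Omega$.

In the construction of C.2, match $\hat a$, $r_V$ and $\partial_V\hat\Omega$ at the corner $(u_0,0)$. Along $V=0$, these quantities obey the same transport equations (2), (4) and (5) from either side, so they match along the horizon. The metric is then $C^1$ and the spinor is continuous. Since $r_V/\hat\Omega^2$ has no jump, the $VV$ constraint also holds across the horizon. The function $\hat a(u_0,V)$ remains free for $V>0$. ∎

## References

[1] D. Christodoulou, *The Formation of Black Holes in General Relativity* (EMS, 2009).

[2] V. Cardoso, J. L. Costa, K. Destounis, P. Hintz and A. Jansen, Phys. Rev. Lett. **120**, 031103 (2018).

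[3] S. Hod, arXiv:1801.07261; V. Cardoso et al., arXiv:1808.03631; Y. Mo et al., arXiv:1808.03635.

[4] O. J. C. Dias, H. S. Reall and J. E. Santos, arXiv:1808.04832.

[5] B. Ge, J. Jiang, B. Wang, H. Zhang and Z. Zhong, arXiv:1810.12128.

[6] K. Destounis, *Charged Fermions and Strong Cosmic Censorship*, arXiv:1811.10629.

[7] M. Rahman, arXiv:1905.06675; X. Liu et al., arXiv:1909.07904; P. Li, M. Wang and J. Jing, arXiv:2602.23083.

[8] P. Hintz, arXiv:2504.01734.

[9] J. L. Costa, P. M. Girão, J. Natário and J. D. Silva, arXiv:1707.08975.

[10] F. Rossetti, arXiv:2309.14420.

[11] L. Tresoldi, arXiv:2611.03708.

[12] F. Finster, J. Smoller and S.-T. Yau, arXiv:gr-qc/9801079 and gr-qc/9810048; J. F. Ventrella and M. W. Choptuik, arXiv:gr-qc/0304007.

[13] E. Poisson and W. Israel, Phys. Rev. D **41**, 1796 (1990).

[14] M. Dafermos and Y. Shlapentokh-Rothman, arXiv:1805.08764.

[15] H. Suzuki, E. Takasugi and H. Umetsu, Prog. Theor. Phys. **100**, 491 (1998).

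[16] T. Faulkner, H. Liu, J. McGreevy and D. Vegh, arXiv:0907.2694.

[17] A. Davey, O. J. C. Dias and D. Sola Gil, arXiv:2404.03724.

[18] J. Joykutty, *Existence of zero-damped quasinormal frequencies for nearly extremal black holes*, Ann. Henri Poincaré **23** (2022).

[19] K.-J. Engel and R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations* (Springer, 2000), Corollary IV.2.11.

[20] M. Dafermos, Ann. Math. **158**, 875 (2003); M. Van de Moortel, arXiv:1704.05790.
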